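# The dimension of the locus of theta divisors with a point of given multiplicity

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $\mathcal A_g$ be the moduli space of complex principally polarized abelian varieties $(A,\Theta)$ of dimension $g$, with $\Theta$ symmetric, and let $\mathcal X_g\to\mathcal A_g$ be the universal family. For $m\ge0$ put
$$T_m(A)=\{x\in A\mid \operatorname{mult}_x\Theta\ge m\}.$$
These sets form a closed subset $T_m^g\subset\mathcal X_g$, whose image in $\mathcal A_g$ we denote by $F_m^g$. Inside $F_m^g$ lies the locus $(\partial^{m-2}\theta)_{\rm null}$, where some two-torsion point has multiplicity at least $m$ and congruent to $m$ modulo 2. This paper is concerned with the dimensions of these loci.

For a single abelian variety, the sharp bound on $\dim T_m(A)$ is due to Kollár [Ko] and Ein–Lazarsfeld [EL]. In moduli, the case $m=2$ is classical: $F_2^g$ is the Andreotti–Mayer divisor [AM, Mu, De]. Much less is known for $m\ge3$; see the survey [GH3]. Grushevsky and Salvati Manni [GS1] made four conjectures about $m=3$ and $m=4$. Writing $G_s=\{A\mid \dim T_3(A)\ge s\}$, they are
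$$\operatorname{codim}(\partial\theta)_{\rm null}=\operatorname{codim}G_0=g,\qquad \operatorname{codim}_{\mathcal X_g}T_3^g=2g,$$
$$\operatorname{codim}(\partial^2\theta)_{\rm null}=2g-2,\qquad \operatorname{codim}G_s\ge g+s .$$
The codimension of $(\partial\theta)_{\rm null}$ was determined for $g\le5$ (see [GH1, GH2]), and in every genus for the components containing the products of elliptic curves [GS2]. To our knowledge, the best general bound for $G_s$ in the literature is $\operatorname{codim}G_s\ge s+3$, due to Ciliberto and van der Geer [CG2]. It does not grow with $g$.

We prove the four conjectures, and we determine the dimension for every multiplicity once the genus is large. Put
$$N(g)=\tfrac12g(g+1),\qquad d(g,m)=N(g-m+1)+g-1 .$$

**Theorem 0.1.** *Let $m\ge2$ and $g\ge16m^2$. Then $T_m^g$, $F_m^g$ and $(\partial^{m-2}\theta)_{\rm null}$ all have dimension $d(g,m)$. In particular,*
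$$\operatorname{codim}_{\mathcal A_g}F_m^g=(m-2)g-\binom{m-1}{2}+1 .$$

For the first two higher multiplicities we obtain results in every genus.

**Theorem 0.2.** *For every $g\ge3$, the locus $T_3^g$ has codimension $2g$ in $\mathcal X_g$. Consequently $\operatorname{codim}G_s\ge g+s$, and both $G_0$ and $(\partial\theta)_{\rm null}$ have codimension $g$.*

**Theorem 0.3.** *For every $g\ge4$, the locus $(\partial^2\theta)_{\rm null}$ has codimension $2g-2$.*

For $m\ge4$ and $m\le g<16m^2$ we do not determine $\dim T_m^g$. We show only that it lies between $d(g,m)$ and $d(g,m)+16m^2-g$.

The number $d(g,m)$ comes from products. Take $m-2$ elliptic curves and an abelian variety of dimension $g-m+2$ with a vanishing even theta constant. Such products form a subvariety of $(\partial^{m-2}\theta)_{\rm null}$ of dimension $d(g,m)$, as observed in [GS1]. So only the upper bounds need proof.

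We prove them by induction on $g$, passing to the boundary of the Satake compactification $\mathcal A_g^*=\mathcal A_g\sqcup\mathcal A_{g-1}\sqcup\dots\sqcup\mathcal A_0$. Degenerations of torus rank one were used for such questions in [Mu, CG2, GS1]. The obstacle, pointed out in [GS1], is that a component of the locus was not known to admit one. The theorem of Keel and Sadun [KS] shows that subvarieties of codimension at most $g$ reach the boundary, but it does not control the torus rank. We remove this obstacle as follows.

**Theorem 0.4.** *Let $Z\subset\mathcal A_g$ be an irreducible closed subvariety of codimension at most $(g-2)^2/16$. Then the closure of $Z$ in $\mathcal A_g^*$ meets the stratum $\mathcal A_{g-1}$.*

To prove it, we intersect $Z$ with a Hecke translate of the product of a modular curve and a compact Shimura variety. Along the intersection only the elliptic factor can degenerate. The use of the Ax–Schanuel theorem to produce such intersections is taken from the work of Grushevsky, Mondello, Salvati Manni and Tsimerman on compact subvarieties [GMST]; see also [ES, KU].

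In small genus Theorem 0.4 is too weak. There we cut $Z$ by hyperplanes and apply the results of [GMST]. This gives a degeneration of rank at most three with a large abelian part, which we analyze directly.

Section 1 states the results that we quote and proves two lemmas. Section 2 constructs the degenerations. Section 3 derives the equations satisfied by a limit of multiple points. Theorems 0.1–0.3 are proved in Section 4.

## 1. Preliminaries

We fix a level 8 structure, so that the universal family and its theta divisor exist as varieties, and we raise the level when necessary. This does not affect dimensions. The dimension of a reducible set is the largest dimension of its components.

We write $t(g,m)=\dim T_m^g$, which is $-\infty$ if the set is empty. For a fixed abelian variety $B$ we write $s_j=s_j(B)=\dim T_j(B)$, with $s_j=-1$ if $T_j(B)$ is empty.

**Theorem 1.1.** *Let $(B,\Theta)$ have dimension $h$.*

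1. *[Ko, Chapter 17], [EL, Corollary 2]. If $T_j(B)\neq\emptyset$, then $s_j\le h-j$. If equality holds and $j\ge2$, then $(B,\Theta)$ is a product of $j$ nonzero principally polarized abelian varieties.*
2. *[AM], [CG1, CG2]. The general theta divisor is smooth. For $1\le s\le h-3$, the locus $\{s_2\ge s\}$ has codimension at least $s+2$ in $\mathcal A_h$.*

Decomposable varieties have codimension $h-1$. Hence $\{s_2\ge s\}$ has codimension at least $s+1$ for every $s\ge0$, and
$$t(h,j)\le d(h,j)\quad(j=0,1,2),\qquad t(h,h)=h. \tag{1.1}$$

For $x\in T_j(B)$, let $P_x$ be the term of degree $j$ in the Taylor expansion of the theta function at $x$. These terms form a section of $\operatorname{Sym}^j(T_0^*B)\otimes\mathcal O(\Theta)$ on the reduced set $T_j(B)$. This section vanishes exactly on $T_{j+1}(B)$.

**Lemma 1.2.**

1. *For a nonzero form $P$ of degree $j$, the set $\{x\in T_j(B)\mid P_x\in\mathbb CP\}$ has dimension at most $s_{j+1}+1$.*
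2. *Let $B$ be simple, let $a\in B$ be non-torsion, and let $\Sigma\subset B$ be an irreducible closed subvariety of positive dimension. Suppose that for general $x\in\Sigma$ the points $x$ and $x+a$ are smooth points of $\Theta$ with proportional gradients. Then $s_2\ge\dim\Sigma-1$.*

*Proof.* (1) The set is projective. On it, $P_x/P$ is a section of the ample bundle $\mathcal O(\Theta)$ with zero set $T_{j+1}(B)$.

(2) The ratio of the gradients is a nonzero rational section of $\mathcal O((\Theta-a)-\Theta)$ on the normalization $\tilde\Sigma$. Since $\Sigma$ generates $B$, the map $\operatorname{Pic}^0B\to\operatorname{Pic}^0\tilde\Sigma$ has finite kernel, so this bundle is nontrivial. The section therefore has a zero or a pole along a divisor. Along that divisor one of the two gradients vanishes. ∎

A point of $\mathcal A_g$ is *Hodge generic* if its Mumford–Tate group is $\mathrm{GSp}_{2g}$. A subvariety is Hodge generic if it contains such a point. Since $\mathrm{PGSp}_{2g}$ is simple, no proper weakly special subvariety of positive dimension is Hodge generic. We denote the Siegel space by $\mathbb H_g$.

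**Theorem 1.3.**

1. *(Ax–Schanuel, [MPT, Theorem 1.1].) Let $Z\subset\mathcal A_g$ be irreducible of codimension $c$, with preimage $\tilde Z\subset\mathbb H_g$, and let $V\subset\mathbb H_g$ be an irreducible algebraic subvariety. Every component of $V\cap\tilde Z$ of dimension greater than $\dim V-c$ maps into a proper weakly special subvariety.*
2. *[GMST, Theorems A and B]. An irreducible compact subvariety of $\mathcal A_g$ has dimension at most $g-1$ if it is Hodge generic, or if $g\le15$.*

The next lemma reduces questions about large subvarieties to the Hodge generic case.

**Lemma 1.4.** *Let $Z\subset\mathcal A_g$ be irreducible and closed, with $\dim Z>g(g+2)/4$. Then there are a decomposition $g=g_1+g_2$ with $g_1>g/2$ and $g_2\ge0$, a finite morphism $f:\mathcal A_{g_1}\times\mathcal A_{g_2}\to\mathcal A_g$ (at suitable levels), and an irreducible closed $Z'$ with $f(Z')=Z$, such that:*

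1. *$f(A_1,A_2)$ is isogenous to $A_1\times A_2$, by an isogeny of families;*
2. *the first coordinate of a very general point of $Z'$ is Hodge generic.*

*Proof.* Let $\mathfrak g$ be the complex Lie algebra of the derived generic Mumford–Tate group of $Z$, acting on $V=H^1(A,\mathbb C)$. Let $\mathfrak g_i$ be its simple factors of noncompact type, and let $d_i$ be the dimensions of the associated Hermitian domains. Then $\dim Z\le\sum d_i$.

Put $V_i=\mathfrak g_iV$. The Hodge cocharacter has only two weights on $V$, so $\mathfrak g_i$ acts trivially on $V_j$ for $j\ne i$. Thus the $V_i$ are independent symplectic subspaces, say of dimensions $2n_i$. We have $\sum n_i\le g$ and $d_i\le N(n_i)$.

The classification of symplectic embeddings ([Sa], [Dl, 1.3]) gives $d_i\le n_i^2/4$ unless $\mathfrak g_i=\mathfrak{sp}(V_i)$. Indeed, the other possibilities are:

| Factor | $d_i$ | Lower bound for $n_i$ |
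|---|---|---|
| $\mathfrak{sp}_{2n}$, with multiplicity at least two | $N(n)$ | $2n$ |
| $\mathfrak{su}(p,q)$, $p+q\ge3$ | $pq$ | $p+q$ |
| $\mathfrak{so}^*(2n)$, $n\ge4$ | $N(n-1)$ | $2n$ |
| $\mathfrak{so}(n,2)$, $n\ge5$ | $n$ | $n$ |

Hence $d_i\le n_i(g+2)/4$, unless $\mathfrak g_i=\mathfrak{sp}(V_i)$ and $n_i>g/2$. By the hypothesis on $\dim Z$ this exception occurs, say for $i=1$.

A Galois conjugate of $\mathfrak g_1$ different from $\mathfrak g_1$ would commute with $\mathfrak g_1$, and so would act trivially on $V_1$. The corresponding conjugate of $V_1$ would then meet $V_1$ trivially, which is impossible because $\dim V_1>g$. So $V_1$ is defined over $\mathbb Q$, and $V=V_1\oplus V_1^\perp$ gives the required isogeny decomposition, with $g_1=n_1$. ∎

## 2. Degenerations of large families

For a closed subvariety $Z\subset\mathcal A_g$, let $\partial Z$ be its boundary in $\mathcal A_g^*$. Then $\partial Z$ meets $\mathcal A_{g-k}$ if and only if some curve in $Z$ has a semistable degeneration of torus rank $k$. This rank is invariant under isogeny.

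**Proposition 2.1.** *Theorem 0.4 holds when $Z$ is Hodge generic.*

*Proof.* Let $c=\operatorname{codim}Z$. We may assume $c>0$. Put $n=\lfloor(g-1)/2\rfloor$.

Take a Hermitian space of dimension $n$ over a quartic CM field, with signatures $(\lfloor n/2\rfloor,\lceil n/2\rceil)$ and $(n,0)$. Its unitary group is anisotropic. It therefore defines a compact Shimura variety of dimension $\lfloor n^2/4\rfloor\ge c$, parametrizing abelian varieties of dimension $2n$; these are the examples used in [GMST]. Adding a fixed elliptic factor if $g-1$ is odd, we obtain an algebraic submanifold $D\subset\mathbb H_{g-1}$ with $\dim D\ge c$, whose stabilizer in $\mathrm{Sp}_{2g-2}(\mathbb Z)$ acts cocompactly. We embed $\mathbb H_1\times D$ in $\mathbb H_g$ by block diagonal matrices.

Choose a Hodge generic point $x\in\tilde Z$, a point $y_0\in D$, and $\gamma_0\in\mathrm{Sp}_{2g}(\mathbb R)$ with $\gamma_0(i,y_0)=x$. Consider
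$$\{y\in D\mid\gamma_0(i,y)\in\tilde Z\}. \tag{2.1}$$
This set has dimension exactly $\dim D-c$ at $y_0$. Otherwise, by Theorem 1.3(1), the image of $x$ would lie on a proper weakly special subvariety of positive dimension.

Hence there is a small closed $c$-dimensional holomorphic ball $U\subset D$, centered at $y_0$, which meets (2.1) only at $y_0$. The intersection number of $\gamma_0(i,U)$ with $\tilde Z$ is positive, and it is unchanged by small perturbations. Since $\mathrm{Sp}_{2g}(\mathbb Q)$ is dense in $\mathrm{Sp}_{2g}(\mathbb R)$, there is a rational $\gamma$ such that $\gamma(\tau_1,U)$ meets $\tilde Z$ for all $\tau_1$ near $i$.

The map $(\tau_1,y)\mapsto\gamma(\tau_1,y)$ descends to a morphism $f:C\times K\to\mathcal A_g$, where $C$ is an open modular curve and $K$ is a projective quotient of $D$. The image of $f^{-1}(Z)$ in $C$ is Zariski closed and contains a disc, so it is all of $C$.

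Choose a curve in $f^{-1}(Z)$ dominating $C$. At a place of this curve above a cusp, the elliptic factor degenerates, while the other factor stays in the compact family $K$. The torus rank there is one. ∎

*Proof of Theorem 0.4.* Let $c=\operatorname{codim}Z$. We have $c<g^2/4$, so Lemma 1.4 applies. Let $Z_1\subset\mathcal A_{g_1}$ be a component, through a very general point of $Z'$, of a fiber of $Z'\to\mathcal A_{g_2}$. It is Hodge generic, and its codimension is at most
$$c-g_1g_2\le\frac{(g-2)^2}{16}-g_1g_2\le\frac{(g_1-2)^2}{16}.$$
By Proposition 2.1, $Z_1$ has a degeneration of torus rank one. Hence so does $Z$. ∎

The following substitute holds in every genus.

**Proposition 2.2.** *Let $g\ge3$, and let $Z\subset\mathcal A_g$ be irreducible and closed, of codimension at most $2g-3$. Then $\partial Z\ne\emptyset$ and $\dim\partial Z\ge\dim Z-g$.*

*Proof.* We have $\dim Z\ge N(g-3)+g\ge g$. Suppose the conclusion fails. Cut the closure of $Z$ by $\dim Z-g$ general hyperplanes through a very general point $x$. The section misses $\partial Z$. Its component $C$ through $x$ is therefore a compact subvariety of dimension $g$, and $T_xC$ is a general subspace of $T_xZ$. For $g\le6$ this contradicts Theorem 1.3(2).

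For $g\ge7$ we have $\dim Z>g(g+2)/4$, and Lemma 1.4 applies. The projection of $Z'$ to $\mathcal A_{g_1}$ has dimension at least
$$\dim Z-N(g_2)>g(g+2)/8\ge g.$$
So a lift of $C$ projects generically finitely onto a compact Hodge generic subvariety of $\mathcal A_{g_1}$, of dimension $g\ge g_1$. This again contradicts Theorem 1.3(2). ∎

## 3. Multiple points at the boundary

Let $W\subset T_m^g$ be irreducible and closed, let $Z\subset\mathcal A_g$ be its image, and put $e=\dim W-\dim Z$. Fix a smooth toroidal compactification of $\mathcal X_g$ [FC, Chapter VI]. The boundary of the normalized closure of $W$ has pure dimension $\dim W-1$ and maps onto $\partial Z$.

Let $E$ be a component of this boundary. Its general point lies over some stratum $\mathcal A_h$. We call $k=g-h$ the *rank* of $E$, and we let $Y\subset\mathcal A_h$ be the closure of its image. When Theorem 0.4 applies, we can choose $E$ with $k=1$. When Pro-position 2.2 applies, we can choose $E$ with $\dim Y\ge\dim Z-g$.

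Write
$$\tau=\begin{pmatrix}\tau'&b\\ b^t&\tau''\end{pmatrix},\qquad z=(z',z''),$$
with blocks of sizes $h$ and $k$. Moving the cusp to standard position translates $\Theta$ by a two-torsion point, which we absorb in $z$. Then
$$\theta(\tau,z)=\sum_{v\in\mathbb Z^k}\exp\Big(2\pi i\big(\tfrac12v^t\tau''v+v^tz''\big)\Big)\,\theta(\tau',\beta(v)),\qquad\beta(v)=z'+bv. \tag{3.1}$$

Let $\mathcal Q$ be the space of complex polynomials of degree at most two on $\mathbb Z^k$, modulo constants. It has dimension $N(k)+k$. We consider triples $(\tau',\beta,\psi)$, where $\tau'\in\mathbb H_h$, the map $\beta:\mathbb Z^k\to\mathbb C^h$ is affine, and $\psi\in\mathcal Q$. We write $B$ for the abelian variety defined by $\tau'$, write $\sigma$ for the quadratic part of $\psi$, and put $c_v=\exp(2\pi i\psi(v))$.

**Lemma 3.1.** *There are a real polynomial $\varphi\in\mathcal Q$ with positive definite quadratic part, and a connected complex manifold $M$ of triples $(\tau',\beta,\psi)$, with the following properties.*

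1. *$\dim M=\dim W$, and $B$ runs through a Zariski dense subset of $Y$.*
2. *The fibers of the projection of $M$ to $(\tau',b,\sigma)$ have dimension at least $e$.*
3. *Let $p$ be a nonzero polynomial on $\mathbb Z^k$ of degree less than $m$, and let $S(p)$ be the set of minimizers of $\varphi$ on $\{p\ne0\}$. At every point of $M$, the function*
$$w\longmapsto\sum_{v\in S(p)}p(v)\,c_v\,\theta(\tau',\beta(v)+w) \tag{3.2}$$
*vanishes to order at least $m-\deg p$ at $w=0$.*

*Proof.* Take local coordinates $(y,q)$ at a general point of $E$, with $E=\{q=0\}$. By the construction of toroidal compactifications, $\tau'$, $b$ and $z'$ are holomorphic in $(y,q)$, and
$$\tfrac12v^t\tau''v+v^tz''=\frac{\log q}{2\pi i}\,\varphi(v)+\psi(v).$$
Here $\psi$ is holomorphic in $(y,q)$, and $\varphi$ is a fixed rational polynomial with positive definite quadratic part $Q$.

The toroidal stratum below the general point of $E$ has local coordinates $\tau'$, $\beta$, and $\psi$ modulo a subspace containing $\varphi$. Since $E$ is generically finite over its image in this stratum, the map $y\mapsto(\tau',\beta,\psi\bmod\mathbb C\varphi)|_{q=0}$ is an immersion near a general point. Let $M$ be the set of triples $(\tau',\beta,\psi+\lambda\varphi)|_{q=0}$ with $\lambda\in\mathbb C$. This gives (1).

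Choose a toroidal compactification of $\mathcal A_g$ whose fan contains the ray through $Q$. Then $(\tau',b,\sigma\bmod\mathbb CQ)$ are local coordinates on the corresponding boundary divisor. Their values at $q=0$ lie in the boundary of $Z$, which has dimension $\dim Z-1$. So the projection in (2) has rank at most $\dim Z$, which proves (2).

For (3), apply $p\big(\tfrac1{2\pi i}\partial_{z''}\big)$ to (3.1). Along $W$ the result vanishes to order at least $m-\deg p$ in $z'$. The term indexed by $v$ is $O(|q|^{\varphi(v)}e^{C|v|^2})$ for some constant $C$. We may therefore divide by the lowest power of $q$ and let $q\to0$, obtaining (3.2). Adding $\lambda\varphi$ to $\psi$ only multiplies (3.2) by a nonzero constant. ∎

We shrink $M$ so that the numbers $s_j=s_j(B)$ are constant, and so that the multiplicities of $\Theta$ at the finitely many points $\beta(v)$ used below are constant. Then
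$$\dim Y+s_j\le t(h,j)\qquad\text{whenever }s_j\ge0. \tag{3.3}$$
We estimate $\dim M$ by fixing coordinates one after another and adding the dimensions of the sets in which they can move. We call a quantity *determined* if it is confined to a countable set.

Let $S=S(1)$. We use the classical observation of Voronoi that distinct points of $S$ are incongruent modulo 2. Otherwise their midpoint would be a lattice point with a smaller value of $\varphi$.

**Lemma 3.2.** *Suppose $\mu=m-k\ge1$. Then one of the following holds.*

- *(I) $\beta(v)\in T_{\mu+1}(B)$ for all $v\in S$.*
- *(II) $S$ has $2^k$ points and spans $\mathbb R^k$ affinely. All the points $\beta(v)$, $v\in S$, have multiplicity exactly $\mu$, with proportional forms $P_{\beta(v)}$. The pair $(\tau',\beta)$ determines $\psi|_S$ up to a constant, and $\psi$ then moves in at most $k$ dimensions.*

*In case (II),*
$$\dim W\le\dim Y+s_\mu+k(s_{\mu+1}+1)+k. \tag{3.4}$$

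*Proof.* For $a\in\mathbb Z^k$ put $p_a(v)=\prod_i(v_i-a_i+1)$. This is odd exactly when $v\equiv a\pmod 2$. The differences $p_a-p_{a'}$ have degree at most $k-1$.

If every function on $S$ is the restriction of a polynomial of degree at most $k-1$, then (3.2) gives (I). This is the case when $S$ misses a class $a'$ modulo 2, because the matrix $\big((p_a-p_{a'})(v)\big)_{a,v\in S}$ is then the identity modulo 2.

Otherwise $|S|=2^k$. The $p_a$ with $a\in S$ span all functions on $S$, so (3.2) gives $\beta(v)\in T_\mu(B)$ for $v\in S$. The polynomials of degree at most $k-1$ span a hyperplane of functions, given by an equation $\sum r_vp(v)=0$ with coprime integers $r_v$. Testing on $p_a-p_{a'}$ shows that all the $r_v$ are odd. The terms of degree $\mu$ in (3.2) now give
$$c_vP_{\beta(v)}=r_vP\qquad(v\in S)$$
for a single form $P$. If $P=0$, we have (I).

If $P\ne0$, the ratios of the $c_v$ are determined by $(\tau',\beta)$. The functions $1$, $v_i$ and $v_iv_j$ for $i<j$ are independent on $S$, since they are so modulo 2. Hence $S$ spans affinely, and at most $k$ parameters remain for $\psi$. This is (II).

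Finally, $\beta$ is determined by its values at $k+1$ affinely independent points of $S$. The first value moves in $T_\mu(B)$. By Lemma 1.2(1), each of the others then moves in at most $s_{\mu+1}+1$ dimensions. This gives (3.4). ∎

We can now treat rank one completely.

**Proposition 3.3.** *Let $k=1$ and $m\ge3$. Then either*
$$\dim W\le t(h,m-1)+1, \tag{3.5}$$
*or $s_m\ge0$ and*
$$\dim W\le\dim Y+s_m+h-m+3. \tag{3.6}$$
*If $m\ge4$ and the general member of $Y$ is indecomposable, the second alternative holds with strict inequality.*

*Proof.* By Theorem 1.1(1), it suffices to prove the statement with (3.6) replaced by
$$\dim W\le\dim Y+s_m+\max(s_{m-1}+2,\ s_{m-2}+1). \tag{3.7}$$
Here $\dim\mathcal Q=2$. After translating $v$, we have $S=\{0,1\}$ or $S=\{0\}$.

Let $S=\{0,1\}$. In case (I) of Lemma 3.2 we have $\dim W\le\dim Y+2s_m+2$, which implies (3.7). In case (II), inequality (3.4) gives (3.5) if $s_m=-1$, and (3.7) otherwise.

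Let $S=\{0\}$. Then $\beta(0)\in T_m(B)$. If $\beta(1)$ or $\beta(-1)$ lies in $T_{m-1}(B)$, we obtain (3.7). Suppose neither does. The polynomials $v(v\pm1)$ show that both lie in $T_{m-2}(B)$. The polynomial $p=v$ then shows that $S(p)=\{1,-1\}$ and $c_1P_{\beta(1)}=c_{-1}P_{\beta(-1)}\ne0$. So $\psi(1)-\psi(-1)$ is determined by $(\tau',\beta)$, and $\dim W\le\dim Y+s_m+s_{m-2}+1$. ∎

In rank two we also need the second lowest terms of the expansion.

**Lemma 3.4.** *Let $k=2$, $m\ge3$ and $S=\{v_0,v_1\}$. Let $\ell$ be a primitive integral affine function vanishing on $S$, and put $S'=S(\ell)$. Then one of the following holds.*

- *(a) $\beta(v)\in T_{m-2}(B)$ for all $v\in S'$.*
- *(b) $\beta(v)\in T_{m-3}(B)$ for all $v\in S'$, and $\psi$ moves in at most two dimensions when $(\tau',\beta)$ is fixed.*

*Proof.* For $v\in S'$, strict convexity shows that the triangle $v_0v_1v$ contains no further lattice point. Hence $\ell(v)=\pm1$. Each of these two lines contains at most two points of $S'$.

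If $|S'|\le3$, its points are affinely independent. Applying (3.2) to $\ell p$ with $p$ affine gives (a).

If $|S'|=4$, no three of its points are collinear. They impose independent conditions on quadratic polynomials, and their unique affine relation has nonzero coefficients $r_v$. Using $\ell p$ with $\deg p\le2$ gives $\beta(v)\in T_{m-3}(B)$; for $m=3$ there is nothing to prove. Using $\ell p$ with $\deg p\le1$ gives $\ell(v)c_vP_{\beta(v)}=r_vP$ in degree $m-3$. If $P=0$, we have (a). Otherwise three independent linear functions on the five-dimensional space $\mathcal Q$ are determined, and we have (b). ∎

## 4. Proof of the main theorems

We will use the identities
$$d(g,m)=d(g-k,m-k)+k,\qquad d(g,m)=d(g-1,m)+g-m+2. \tag{4.1}$$
We begin with triple points, which start the induction for the other two theorems.

*Proof of Theorem 0.2.* We prove $t(g,3)\le d(g,3)=N(g)-g$ by induction on $g$. The other assertions then follow from the example in the introduction and from $\dim G_s+s\le t(g,3)$.

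Suppose that a component $W$ of $T_3^g$ has $\dim W>d(g,3)$. By Theorem 1.1(1), $e\le g-3$. If $e=g-3$, then $Z$ consists of triple products, so $\dim Z\le N(g-2)+2$ and $\dim W\le d(g,3)$. Thus $e\le g-4$. In particular the case $g=3$ is settled.

Proposition 2.2 now applies. Choose $E$ with $\dim Y\ge\dim Z-g$.

If $k=1$, then Proposition 3.3, together with (1.1), (3.3), (4.1) and induction, gives $\dim W\le d(g,3)$. If $k\ge3$, then $\dim W\le N(g-3)+g+e<d(g,3)$. So $k=2$ and $h=g-2$. Our assumptions become
$$\dim W\ge N(h)+h+2,\qquad\operatorname{codim}_{\mathcal A_h}Y\le e\le h-2. \tag{4.2}$$
Non-simple abelian varieties form a countable union of subvarieties of codimension at least $h-1$. So a very general $B\in Y$ is simple. By induction $F_3^h$ is empty or has codimension at least $h$, so $T_3(B)=\emptyset$. In particular $|S|\ge2$.

We claim that
$$s_2\ge0\quad\text{and}\quad s_2\ge e-1. \tag{4.3}$$
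On a fiber as in Lemma 3.1(2), only $z'$ and the linear part of $\psi$ vary.

In case (I) of Lemma 3.2, the points $\beta(v)$, $v\in S$, have multiplicity exactly two. So $s_2\ge0$, and $z'$ moves in at most $s_2$ dimensions. Equation (3.2) with $p=1$ gives
$$\sum_{v\in S}c_vP_{\beta(v)}=0, \tag{4.4}$$
which is a nontrivial condition on the two linear coefficients of $\psi$. Thus $e\le s_2+1$.

In case (II), if $s_2=-1$, then (3.4) gives $\dim W\le N(h)+h+1$, contrary to (4.2). The same bound holds if all the differences $\beta(v)-\beta(v')$, for $v,v'\in S$, are torsion, since $\beta$ is then determined by one point of $\Theta$. So $s_2\ge0$, and at a very general point of $M$ some difference $a=\beta(v)-\beta(v')$ is non-torsion. On the fiber through this point, the linear part of $\psi$ is determined by $z'$. Hence $\beta(v')$ sweeps out a set of dimension at least $e$. If $e>0$, Lemma 1.2(2), applied to a component of its Zariski closure, gives $s_2\ge e-1$. This proves (4.3).

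Combining (4.2), (4.3) and Theorem 1.1, we get
$$s_2+1\le\operatorname{codim}Y\le e\le s_2+1.$$
Thus $\operatorname{codim}Y=s_2+1$ and $s_2\le h-3$. Theorem 1.1(2) forces $s_2=0$. So $Y$ is a divisor and $h\ge3$. To contradict (4.2), it now suffices to show that for fixed $\tau'$ the pair $(\beta,\psi)$ moves in at most $h+2$ dimensions.

*Case (II).* The Gauss map of the irreducible divisor $\Theta$ is generically finite [BL, 4.4]. Its fibers have dimension at most one, by Lemma 1.2(1). The fibers of dimension one therefore lie over a set of dimension at most $h-3$. The map $\beta$ is determined by three points of a common fiber, so it moves in at most $\max(h-1,(h-3)+3)=h$ dimensions. At most two parameters remain for $\psi$.

*Case (I) with $|S|\ge3$.* The set $S$ spans the plane affinely and $T_2(B)$ is finite, so $\beta$ is determined. Moreover $\dim\mathcal Q=5\le h+2$.

*Case (I) with $S=\{v_0,v_1\}$.* The points $\beta(v_0)$ and $\beta(v_1)$ are determined, so $\beta$ is determined by its value at any one point of $S'$. In case (b) of Lemma 3.4, this gives the bound $h+2$.

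In case (a), the points $\beta(v)$, $v\in S'$, lie on $\Theta$. By (4.4), $\psi$ lies in one of countably many hyperplanes $H=\{\psi(v_1)-\psi(v_0)=\text{const}\}$. If some $\beta(v)$ with $v\in S'$ is singular, then $\beta$ is determined and the dimension is at most four. Otherwise (3.2) gives
$$\sum_{v\in S'}\ell(v)\,c_v\,\nabla\theta(\beta(v))=0,$$
with nonzero gradients. The hyperplane $H$ is invariant under adding $\ell p$ with $p$ affine, and these functions separate the points of $S'$. Hence the exponentials $c_v$ are linearly independent on $H$, and the equation is a nontrivial condition. The dimension is then at most $(h-1)+3$. ∎

*Proof of Theorem 0.3.* Let $r(g)$ be the dimension of the set of two-torsion points in $T_4^g$. This set is empty for $g\le3$. We prove $r(g)\le d(g,4)=N(g)-2g+2$ for $g\ge4$ by induction.

Suppose that a component $W$ of this set has $\dim W\ge d(g,4)+1=N(g-3)+g$. Here $e=0$. By Proposition 2.2 we may choose $E$ with $\dim Y\ge N(g-3)$. In particular $k\le3$.

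On $W$ we have $z=\tau\varepsilon+\delta$ with $\varepsilon,\delta\in\frac12\mathbb Z^g$. We use $u=v+\varepsilon''$ as the summation variable. Then $\varphi$ is an even function of $u$,
$$\beta(u)=\tau'\varepsilon'+\delta'+bu,$$
and $\psi$ is determined by $b$ and $\sigma$. If $\varepsilon''$ is integral, then $S=\{0\}$, so $\beta(0)$ is a two-torsion point in $T_4(B)$ and $\dim Y\le r(h)$.

*Rank one.* If $\varepsilon''$ is not integral, Lemma 3.2 gives $\beta(\frac12)\in T_3(B)$. So $\dim W\le t(h,3)+1\le d(g,4)$, by Theorem 0.2. If $\varepsilon''$ is integral, the polynomial $u(u+1)$ gives $\beta(1)\in T_2(B)$. So $\dim W\le r(h)+(h-2)+1\le d(g,4)$. This rank one step is the reduction found in [GS1].

*Ranks two and three.* If $T_{5-k}(B)=\emptyset$, then case (II) of Lemma 3.2 holds, and (3.4) gives $\dim W\le t(h,4-k)+k\le d(g,4)$. This covers $k=3$, where $Y=\mathcal A_h$.

There remains $k=2$ with $T_3(B)\ne\emptyset$. Since $\dim Y\ge N(h-1)=t(h,3)$, we have $\dim Y=N(h-1)$ and $s_3=0$. By induction $r(h)<\dim Y$, so $\varepsilon''$ is not integral. It suffices to show that for fixed $\tau'$ the pair $(b,\sigma)$ moves in at most $h+1$ dimensions. Note that $\sigma$ has three parameters, and that $S=-S$ has two or four points.

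Suppose $|S|=4$. In case (I), $b$ is determined, and the dimension is at most three. In case (II), it is at most $s_2+(s_3+1)+2\le h+1$, because $b$ is determined by the values of $\beta$ at two linearly independent points of $S$.

Suppose $S=\{\pm u_1\}$. Then $\beta(u_1)\in T_3(B)$ is determined, and $b$ is determined by the value of $\beta$ at one point of $S'$. The two cases of Lemma 3.4 give the bounds $(h-2)+3$ and $(h-1)+2$. Both equal $h+1$. ∎

*Proof of Theorem 0.1.* Put $\eta(g,m)=\max(0,16m^2-g)$. We prove by induction on $g$ that
$$t(g,m)\le d(g,m)+\eta(g,m)\qquad(0\le m\le g). \tag{4.5}$$
Together with the example in the introduction, this proves the theorem. For $m\le3$, inequality (4.5) follows from (1.1) and Theorem 0.2. So let $m\ge4$.

If $g\le16m$, then
$$t(g,m)\le t(g,2)\le d(g,m)+(m-2)g\le d(g,m)+16m^2-g.$$

Let $g>16m$, and let $W$ be a component of $T_m^g$ with $\dim W>d(g,m)$. Since $e\le g-m$, we have $\dim Z>N(g-m+1)$. Therefore
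$$\operatorname{codim}Z\le(m-1)g\le(g-2)^2/16.$$
By Theorem 0.4 we may choose $E$ of rank one. We apply Proposition 3.3, with $h=g-1$.

If (3.5) holds, then by induction
$$\dim W\le d(g,m)+\eta(g-1,m-1)\le d(g,m)+\eta(g,m).$$
If (3.6) holds strictly, then
$$\dim W\le d(g,m)+\eta(g-1,m)-1\le d(g,m)+\eta(g,m).$$

In the remaining case $Y$ consists of products. Multiplicities add on a product, so
$$\dim Y+s_m\le t(h_1,m_1)+t(h_2,m_2)$$
for some $h_1+h_2=h$ and $m_1+m_2=m$, with $1\le h_1\le h_2$ and $0\le m_j\le h_j$. By (3.6) and (4.1), it suffices to show that
$$\Delta:=t(h_1,m_1)+t(h_2,m_2)-d(h,m)\le\eta(g,m).$$
Put $i=h_1-m_1$.

If $i=0$, then $t(h_1,m_1)=m_1\ge1$ by (1.1). Induction and (4.1) give
$$\Delta\le\eta(h-m_1,m-m_1)\le\eta(g,m).$$

If $i\ge1$, we use $t(h_1,m_1)\le N(h_1)+i$ for the first factor and induction for the second. With $n=h-m+1$, this gives
$$\Delta\le N(m_1+i)-m_1+N(n-i)-N(n)+\eta(h_2,m_2)=\binom{m_1}{2}-i(n-h_1)+\eta(h_2,m_2).$$
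Here $n-h_1\ge h/2-m\ge h/4$. If $\eta(h_2,m_2)=0$, then $\Delta\le(2m^2-h)/4\le\eta(g,m)$. Otherwise $\eta(h_2,m_2)=16m_2^2-h+m_1+i$, and
$$\Delta\le\binom{m_1+1}{2}+16m_2^2-h-i\Big(\frac h4-1\Big)\le16m^2-g.$$
This proves (4.5), and with it Theorem 0.1. ∎
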